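\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}\newcommand{\DD}{\mathbb D}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fsp}{\mathfrak{sp}}\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}\newcommand{\cF}{\mathcal F}
\newcommand{\Qbar}{\overline{\QQ}}\newcommand{\Lbar}{\overline L}
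\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title{Exceptional fibres of hypergeometric families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all symplectic hypergeometric families over the rational numbers have only finitely many algebraic fibres whose motivic Galois group is smaller than the generic one. There is no restriction on the degree or the height of the fibres. This is the motivic form of the Zilber--Pink conjecture for these families. The same holds for the Dwork family when its degree is a large power of a prime $\ell\ge5$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $q_\infty$ and $q_0$ be coprime products of cyclotomic polynomials of the same degree $n$. The rational function $Q=q_\infty/q_0$ determines an irreducible hypergeometric local system $\HH$ of rank $n$ on $U=\PP^1\setminus\{0,1,\infty\}$. We can write
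\begin{equation}\label{eq:gamma}
Q(T)=\frac{\prod_{\gamma_j<0}(T^{-\gamma_j}-1)}{\prod_{\gamma_j>0}(T^{\gamma_j}-1)}
\end{equation}
for a vector $\gamma\in\ZZ^l$ of nonzero integers, no two of which sum to zero. Suppose that $\gamma$ is \emph{prime}, that is, $\gcd(\gamma_1,\dots,\gamma_l)=1$. Put $\Gamma=\prod\gamma_j^{\gamma_j}$, and let $Z_t$ be the variety of dimension $\kappa=l-3$ given in homogeneous coordinates on a torus by
\[
z_1+\dots+z_l=0,\qquad z_1^{\gamma_1}\cdots z_l^{\gamma_l}=\Gamma t .
\]
The realisation theorem of Abdelraouf and Gugiatti \cite{AG} identifies $\HH$ with the weight $\kappa$ part of the primitive cohomology of this family (see Section \ref{sec:realisation} for the case they leave conditional). Each $t\in U(\Qbar)$ thus gives a hypergeometric motive of rank $n$ in the sense of \cite{RV}.

In this paper, we ask how far the local system controls these individual motives. We consider the \emph{symplectic} case $Q(0)=1$, in which $\kappa$ is odd. The monodromy group is then Zariski dense in $\Sp_n$, and the motivic Galois group $M_t$ of the fibre at $t$, in the sense of Andr\'e \cite{Andre}, is a subgroup of $\GSp_n$. We call $t$ \emph{exceptional} if $M_t\ne\GSp_n$. This happens, for example, if the motive splits, if it has real or complex multiplication, or if one of its tensor powers carries an algebraic class not generated by the polarisation.

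For even $n$, let $\cF_n$ be the finite set of all symplectic $Q$ of rank $n$. Our main result is the following.

\begin{thm}\label{thm:main}
The proportion of $Q\in\cF_n$ for which $\gamma$ is prime and $U(\Qbar)$ contains only finitely many exceptional points tends to $1$ as $n\to\infty$.
\end{thm}

Explicit conditions on $Q$ that imply finiteness are given in Theorem \ref{thm:explicit}. The method also applies to the Dwork family:

\begin{thm}\label{thm:dwork}
There is a constant $k_0$ with the following property. If $k\ge k_0$ is a prime, or a power of a prime $\ell\ge5$, then the family of $\gamma=(-k,1,\dots,1)$ has only finitely many exceptional points in $U(\Qbar)$.
\end{thm}

Both theorems rest on a result about an arbitrary family over a curve $C/\QQ$ with full symplectic monodromy of rank at least $6$. In its statement, $\delta$ is the number of points of $C$ that are identified by correspondences preserving the local system. The precise definitions are in Section \ref{sec:setup}.

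\begin{thm}\label{thm:local}
Let $p$ be a sufficiently large prime. For all but finitely many exceptional points $t\in C(\Qbar)$, every completion of $\QQ(t)$ above $p$ has degree at most $7\delta$ over $\QQ_p$.
\end{thm}

We do not treat even weight, and the proofs do not determine the exceptional points. The theorems concern motivic Galois groups: the corresponding statements for Mumford--Tate groups follow if one assumes the Hodge conjecture.

\subsection{Motivation and relation to other works}
Roberts and Rodriguez Villegas \cite[\S4]{RV} observe that $M_t$ is as large as possible for transcendental $t$, and almost always for algebraic $t$. The Zilber--Pink conjecture for variations of Hodge structure \cite{BKU} predicts that there are only finitely many exceptions. Baldi, Klingler and Ullmo \cite{BKU} establish the part of that conjecture that concerns loci of positive dimension. Over a curve, the whole problem lies in the isolated points.

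Cadoret and Tamagawa \cite{CT} prove finiteness for exceptional points of bounded degree. Baldi, Binyamini and Urbanik \cite{BBU} prove that algebraic Hodge generic points are dense. For Shimura varieties, finiteness in all degrees is known in important cases, such as curves in $Y(1)^3$ \cite{Papas}, and a general proof has been announced \cite{OAI}. The period domains in Theorems \ref{thm:main} and \ref{thm:dwork} are not Hermitian, so those results do not apply to them.

Our argument is $p$-adic and borrows from several sources. Lawrence and Venkatesh \cite{LV} combine Frobenius centralisers with an Ax--Schanuel theorem to study points over a fixed number field. Comparing a point with its Frobenius conjugates, and treating ramified points separately, is the strategy of Buium \cite{Buium} and Coleman \cite{Coleman} for torsion points on curves. Dogra and Pandit \cite{Dogra,DP} have carried it over to unlikely intersections in tori and abelian varieties. Here we need a version for period maps with semisimple monodromy, which allows arbitrary ramification and bad reduction.

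\subsection{Sketch of the proofs}
An exceptional point gives a proper subalgebra of $\fsp_n$ that is stable under crystalline Frobenius. This single subalgebra constrains the Hodge filtrations of all the $p$-adic conjugates of the point. When there are many conjugates, the constraints are overdetermined, and the Ax--Schanuel theorem applies.

For this to give finiteness, the tuples of conjugates must lie in a quasi-compact space. This is the main difficulty, as ramified points may approach the boundary of their residue discs. We show that such a point is a zero of a solution of a Picard--Fuchs equation, that this solution has few zeros, and that its zeros come in clusters. It follows that many conjugates of the point are close to each other. This proves Theorem \ref{thm:local}.

A finer count shows that, in our families, exceptional points can only accumulate in local degree $1$ or $2$, and only where Frobenius has an eigenvalue of very large multiplicity. We rule this out by a congruence. For almost all $Q$, a positive proportion of $\HH$ becomes abelian modulo $2$, and for suitable $p$ every Frobenius element permutes the characters that occur in long cycles.

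\subsection*{Structure of the paper}
Section \ref{sec:setup} fixes the notation and recalls the $p$-adic Hodge theory we use. Section \ref{sec:ramified} treats ramified points, and Section \ref{sec:local} proves Theorem \ref{thm:local}. Section \ref{sec:criterion} derives a finiteness criterion, which we apply to hypergeometric families in Section \ref{sec:hgm}. Section \ref{sec:main} proves Theorem \ref{thm:main}.

\section{Set up}\label{sec:setup}

\subsection{Symplectic families}
Let $C$ be a smooth geometrically connected curve over $\QQ$. Let $X\to C$ be smooth and projective, and let $w$ be an odd integer not exceeding the relative dimension. Let $\VV$ be the sum of the irreducible summands with infinite monodromy of the local system $(H^w(X_t,\QQ))_t$. A polarisation gives it a symplectic form.

\begin{dfn}
We call $(C,\VV)$ a \emph{symplectic family} if $\VV$ has rank $n\ge6$ and its monodromy group is Zariski dense in $\Sp_n$.
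\end{dfn}

Fix such a family. Write $\cH$ for its de Rham bundle, $\fg=\fsp_n$, and $\Fl$ for the variety of self-dual flags of the type of the Hodge filtration. Since the monodromy is dense, every germ of the period map has Zariski dense image in $\Fl$. By the theorem of the fixed part, the fibre of $\VV$ at $t\in C(\Qbar)$ is a motive over $\QQ(t)$ in the sense of \cite{Andre}. Its Galois group $M_t\subset\GSp_n$ is reductive, and $t$ is \emph{exceptional} if $M_t\neq\GSp_n$.

A \emph{grading element} is a semisimple $\nu\in\fg$ having the eigenvalue $j-w/2$ with multiplicity the Hodge number $h^{j,w-j}$ of $\VV$, for each $j$. It defines a point of $\Fl$. For a reductive algebraic subalgebra $\fm\subset\fg$, let $Y(\fm)\subset\Fl$ be the set of flags defined by grading elements in $\fm$. This is a finite union of closed orbits of the connected group with Lie algebra $\fm$. If $W=\fg/\fm$ and $W_0$ is the kernel of $\nu$ on $W$, then the orbit defined by $\nu$ has codimension
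\begin{equation}\label{eq:codim}
\tfrac12(\dim W-\dim W_0).
\end{equation}
We write $c(\fm)$ for the codimension of $Y(\fm)$.

\begin{lem}\label{lem:c}
If $\fm\ne\fg$ contains a grading element, then $n-1\le\dim\fg/\fm\le4c(\fm)$. In particular $c(\fm)\ge2$.
\end{lem}
\begin{proof}
The first inequality holds for every proper subalgebra of $\fsp_n$ with $n\ge6$. For the second, let $\nu\in\fm$ be a grading element. The involution $(-1)^{\operatorname{ad}\nu}$ of $\fg$ has fixed algebra $\mathfrak{gl}_{n/2}$, so its trace is $-n/2$. By the Iwasawa decomposition,
\begin{equation}\label{eq:involution}
\text{an involution of a reductive Lie algebra of rank $r$ has trace at least $-r$.}
\end{equation}
Hence the trace on $W$ is at most $0$. So $\dim W_0\le\frac12\dim W$, and we conclude by \eqref{eq:codim}.
\end{proof}

For exceptional $t$, let $\fm_t$ be the normaliser in $\fg$ of $\mathfrak l=\fg\cap\operatorname{Lie}M_t$. It is a proper reductive subalgebra and a submotive of $\fg$, and the Hodge flag at $t$ lies in $Y(\fm_t)$. It is the sum of $[\mathfrak l,\mathfrak l]$ and a Levi subalgebra of the centraliser of $[\mathfrak l,\mathfrak l]$. There are finitely many conjugacy classes of semisimple subalgebras of $\fg$. Therefore the $\fm_t$ fall into finitely many classes over an algebraically closed field.

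\subsection{Correspondences}
Let $S$ be an irreducible variety. We call two dominant morphisms $S\to C$ \emph{equivalent} if they pull $\fsp(\VV)$ back to isomorphic local systems of Lie algebras on a dense open set. Let $\delta$ be the supremum, over all complex curves $S$, of the size of an equivalence class. By restriction to a curve, the same bound holds for every $S$.

\begin{lem}
The number $\delta$ is finite.
\end{lem}
\begin{proof}
Let $C^\circ$ be the locus where the period map is immersive. Consider the triples $(x,y,a)$, where $x,y\in C^\circ$ and $a\colon\fsp(\cH_x)\to\fsp(\cH_y)$ is an isomorphism carrying the germ of the period curve at $x$ onto the germ at $y$. They form an algebraic variety $R$, since agreement of jets of each order is a closed algebraic condition.

Suppose that a fibre of the first projection $R\to C^\circ$ has positive dimension. Then a nonzero element of $\fg$ is tangent to the period curve along an open subset, and so everywhere. Such elements form a monodromy invariant subspace, which must be all of $\fg$. This is absurd, as $\dim\Fl>1$. Hence the fibres are finite, and so have bounded cardinality.

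An isomorphism of irreducible local systems underlying variations of Hodge structure respects the Hodge filtrations up to a shift \cite[1.13]{DelFin}. For the self-dual variation $\fsp(\VV)$ the shift is zero. Distinct equivalent morphisms therefore give, at a general point of $S$, distinct points in one fibre of $R$.
\end{proof}

\subsection{Frobenius structures}
After shrinking $C$, choose a Galois cover $C'\to C$ over $\QQ$, with group $\Delta$, such that two things hold. The summands of finite monodromy become constant on $C'$, and the family has a semistable extension to the smooth completion of $C'$. For large $p$, these data spread out to a smooth proper curve $\mathcal C/\ZZ_p$ with an \'etale boundary divisor $\mathcal D$. Logarithmic crystalline cohomology makes the canonical extension of $\cH$ a convergent log $F$-isocrystal.

\begin{lem}\label{lem:ordinary}
For all large $p$, the generic Newton polygon of $\cH$ on each component of $\mathcal C_{\overline{\FF}_p}$ equals its Hodge polygon.
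\end{lem}
\begin{proof}
Work over an affine open subset of $C'$ with an \'etale coordinate. The connection defines a derivation $\partial$ on the flag bundle of $\cH$. Let $I$ be the ideal of the locus $\Theta$ of flags that are not opposite to the Hodge flag. The zero set of $\sum_k(\partial^kI)$ is a union of formal leaves contained in $\Theta$. There is no such leaf, as period germs are Zariski dense. So finitely many of the $\partial^kI$ generate the unit ideal, and this remains true modulo $p$ for large $p$.

The conjugate filtration modulo $p$ is a horizontal section of the flag bundle. Hence it is generically opposite to the Hodge filtration. By Mazur's theorem \cite{Mazur}, this implies the lemma.
\end{proof}

Fix such a prime $p$. Let $L$ be the completed maximal unramified extension of $\QQ_p$, with Frobenius $\sigma$. The Weil group of $\QQ_p$ acts on $\Lbar$, and we define $\deg g$ by $g|_L=\sigma^{\deg g}$.

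Cover $\mathcal C$ by finitely many affine \emph{charts}, each with an \'etale coordinate $z$ for which $\mathcal D$ is empty or is given by $z=0$. We lift Frobenius by $z\mapsto z^p$. Each residue disc $\DD$ over $L$ has the coordinate $u=z-[\bar z]$, where $[\bar z]$ is a Teichm\"uller lift. We call $\DD$ \emph{punctured} if it meets $\mathcal D$.

Let $D_\DD$ be the $n$-dimensional $L$-space of horizontal sections of $\cH$ on $\DD$. On a punctured disc we allow coefficients in $\mathcal O(\DD)[\log u]$ and put $N=\partial/\partial\log u$. On the other discs we put $N=0$. Normalising $\log p=0$, evaluation at $x\in\DD\setminus\mathcal D$ turns the Hodge flag into a flag $F(x)$ on $D_\DD\otimes\Lbar$.

If the Frobenius lift maps $\DD$ to $\DD'$, the Frobenius structure gives a linear similitude $\Fr\colon D_{\DD'}\to D_\DD$ with $N\,\Fr=p\,\Fr\,N$. The semilinear Frobenius of $D_\DD$ is $\varphi=\Fr\circ\sigma$.

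We use the semistable comparison theorem in the following form \cite{HK,Tsuji,Niziol}. For $x\in C'(\Qbar_p)\cap\DD$, the $p$-adic realisation at $x$ is semistable. Its Dieudonn\'e module over $L$ is $(D_\DD,\varphi,N)$, up to scaling $N$. The resulting identification of $D_\DD\otimes\Lbar$ with $\cH_x$ is evaluation at $x$ composed with $\exp(aN)$, for some $a\in\Lbar$.

Let $t$ be the image of $x$ in $C$, and let $q=p^{f_0}$ be the residue cardinality of $\QQ_p(t)$. Choose $g_0$ of degree $f_0$ fixing $t$, and write $g_0x=\tau x$ with $\tau\in\Delta$. We define
\[
\Phi_x=\Fr^{f_0}\circ\tau_*\in\GSp(D_\DD).
\]
It depends only on $\DD$, $f_0$ and $\tau$.

\begin{lem}\label{lem:conjugates}
Suppose that $t$ is exceptional. There is an $L$-form $\fm(x)\subset\fsp(D_\DD)$ of $\fm_t$ that contains $N$ and is normalised by $\Phi_x$. For every $g$ with $\deg g\ge0$, it satisfies
\[
\Fr^{\deg g}F(gx)\in Y(\fm(x)).
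\]
\end{lem}
\begin{proof}
Let $\fm(x)$ be the Dieudonn\'e module of the $p$-adic realisation of $\fm_t$. It is stable under $\varphi$. It contains $N$, because $N$ normalises the Dieudonn\'e module of $\mathfrak l$. Motivated correspondences are compatible with the comparison isomorphisms, so evaluation at $x$ carries $\fm(x)$ to the de Rham realisation of $\fm_t$. Thus $F(x)\in Y(\fm(x))$.

The de Rham realisation is defined over $\QQ(t)$, so $\fm(gx)=g\,\fm(x)$ and $\fm(\tau x)=\tau_*\fm(x)$. Hence
\[
\Fr^{\deg g}\fm(gx)=\varphi^{\deg g}\fm(x)=\fm(x).
\]
Both remaining assertions follow.
\end{proof}

\section{Ramified points}\label{sec:ramified}
In this section, we show that exceptional points near the boundary of their residue discs have many close conjugates.

\begin{prop}\label{prop:cluster}
Let $x_i\in C'(\Qbar_p)$ be points in one chart, lying above exceptional points, such that $r_i=|u(x_i)|\to1$. For every $m$ there is $\rho<1$ such that, for infinitely many $i$, at least $m$ conjugates of $x_i$ over $L$ lie within distance $\rho$ of $x_i$.
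\end{prop}

We may assume that the $x_i$ lie on one geometric component. A nonzero rational function over $L$ has zeros and poles in only finitely many discs. Its absolute value at $x_i$, and its norm $\|\cdot\|_{r_i}$ on the circle through $x_i$, therefore tend to its Gauss norm. Put $e_i=[L(x_i):L]$. Since $L$ is unramified,
\begin{equation}\label{eq:liouville}
e_i\log(1/r_i)\ge\log p .
\end{equation}

Choose an equivariant embedding $\Fl\subset\PP(E)$, with $E$ an irreducible representation of $\GSp_n$, so ample that each $Y(\fm_t)$ lies in a hyperplane. Let $\cE$ be the associated log $F$-isocrystal. Shrinking the chart over the integers of $L$, we may assume that $\cE$ is free on it. Let $s$ be a nonzero algebraic section of the line in $\cE$ given by the Hodge flag. It generates $\cE$ under the connection, as $\cE$ is irreducible.

The linear forms vanishing on $Y(\fm(x_i))$ form a nonzero space that is defined over $L$ and stable under $N$. So there is such a form $v_i\ne0$ killed by $N$. It is a horizontal section of $\cE^\vee$ on the whole residue disc of $x_i$. The function
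\[
y_i=\langle v_i,s\rangle
\]
is nonzero, analytic on that disc, defined over $L$, and zero at $x_i$. We need two facts about its zeros, counted with multiplicity.

\begin{lem}\label{lem:few}
There is a constant $B$ such that, for large $i$, the function $y_i$ has at most $Be_i$ zeros with $|u|\le r_i$.
\end{lem}

\begin{lem}\label{lem:many}
For every $k$ there is $\rho<1$ such that, for infinitely many $i$, the function $y_i$ has at least $k$ zeros within distance $\rho$ of $x_i$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
Apply Lemma \ref{lem:many} with $k\ge Bm$, and take $i$ as in that lemma with $r_i>\rho$. Suppose that the closed ball of radius $\rho$ about $x_i$ contains $m'$ conjugates of $x_i$. Its conjugates are $e_i/m'$ disjoint balls in the circle $|u|=r_i$, and each contains at least $k$ zeros of $y_i$. Lemma \ref{lem:few} gives $ke_i/m'\le Be_i$, so $m'\ge m$.
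\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:few}]
Let $D_0$ be the space of analytic horizontal sections of $\cE^\vee$ on a residue disc, and let $k$ be the rank of $\cE$. For $0\le r<1$, let $\|v\|_r$ be the maximum of the norms of the coordinates of $v$ on $|u|\le r$. This is a norm on $D_0$ even for $r=0$, as the residue of the connection is nilpotent.

Let $a\ge1$ bound the Frobenius matrix and its inverse on the chart. For $r=0$ and for $r>|p|$, we have
\begin{equation}\label{eq:frobnorm}
a^{-1}\|v\|_r\le\|\varphi v\|_{r^{1/p}}\le a\|v\|_r .
\end{equation}
Let $\omega$ generate $\det D_0$ and write $\varphi\omega=b\,\omega$. The case $r=0$ gives $|b|\ge a^{-k}$. The case $r>|p|$ then gives $\|\omega\|_{r^{1/p}}\le a^{2k}\|\omega\|_r$.

Now $\|\cdot\|_r\le\|\cdot\|_{r^{1/p}}$, and these two norms have a common orthogonal basis. It follows that
\[
\|v\|_{r^{1/p}}\le a^{2k}\|v\|_r\qquad\text{for all }v\in D_0 ,
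\]
with a constant that does not depend on the disc.

The coordinates of $v_i$ are combinations of $y_i$ and its first $k-1$ derivatives, with fixed rational functions as coefficients. So $\|v_i\|_{r_i}\ll\|y_i\|_{r_i}$, and therefore $\|y_i\|_{r_i^{1/p}}\ll\|y_i\|_{r_i}$. If $y_i$ has $Z$ zeros with $|u|\le r_i$, Jensen's formula shows that $Z(1-1/p)\log(1/r_i)$ is bounded. We conclude by \eqref{eq:liouville}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:many}]
Let $\mathcal K$ be the completion of the function field for the Gauss norm. Let $P$ be the minimal differential operator of $s$ in the coordinate $z$. The solutions of $P$ on the generic disc are the series in $\mathcal K[[\xi]]$ that solve $P$ after substituting $z+\xi$ for $z$.

We claim that the solutions with bounded coefficients form a line. The overconvergent $F$-isocrystal defined by $\cE$ is irreducible, because a subobject extends logarithmically \cite[Theorem 6.4.5]{Kedlaya} and is then algebraic. Tsuzuki \cite{Tsuzuki} proves that an irreducible overconvergent $F$-isocrystal on a curve is pure of bounded quotient. This means that its bounded solutions on the generic disc are exactly those of its quotient of maximal slope. By Lemma \ref{lem:ordinary}, the slope cocharacter is conjugate to the Hodge cocharacter, and the extreme weights of the latter on $E$ have multiplicity one. This proves the claim.

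Moreover, a nonzero bounded solution does not vanish at $\xi=0$. Indeed, the operator $\partial_z-\partial_\xi$ preserves bounded solutions and lowers a positive order of vanishing by exactly one.

Now write $y_i=\sum_jc_{ij}(z-z(x_i))^j$, scaled so that the largest of the first $\operatorname{ord}P$ coefficients has absolute value $1$. Each later coefficient is a combination of these first ones, with coefficients given by values at $x_i$ of fixed rational functions.

Choose a nonprincipal ultrafilter. Let $\Omega$ be the field of bounded sequences in $\CC_p$ modulo those that tend to zero along it. Evaluation at the $x_i$ embeds $\mathcal K$ isometrically in $\Omega$. The sequences $c_j=(c_{ij})_i$ define a nonzero solution $y=\sum c_j\xi^j$ over $\Omega$, with $c_0=0$.

A bounded solution over $\Omega$ is an $\Omega$-combination of bounded solutions over $\mathcal K$. This is because its coefficients span a finite-dimensional $\mathcal K$-space, on which all norms are equivalent. Since $c_0=0$, the series $y$ is therefore unbounded. So there are $j\ge k$ and $\rho<1$ such that
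\[
|c_j|\rho^j>|c_{j'}|\rho^{j'}\qquad\text{for all }j'<k .
\]
The same inequalities hold for the $c_{ij}$ for infinitely many $i$. For these $i$, the Newton polygon of $y_i$ gives at least $k$ zeros within distance $\rho$ of $x_i$.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}
We use the following case of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo.

\begin{thm}[{\cite[Theorem A]{BCFN}}]\label{thm:AS}
Let $G$ be a connected semisimple complex group. Let $P\to S$ be a principal $G$-bundle with a flat connection whose Galois group is $G$. Let $V\subset P$ be an algebraic subvariety, and let $\mathcal V$ be an irreducible analytic germ contained in $V$ and in a horizontal leaf. If the image of $\mathcal V$ is Zariski dense in $S$, then $\dim V\ge\dim\mathcal V+\dim G$.
\end{thm}

\subsection{Tuples of conjugates}
Let $t_i$ be pairwise non-conjugate exceptional points, with lifts $x_i\in C'(\Qbar_p)$ in one chart. Fix integers $d_1=0$ and $d_2,\dots,d_m\ge0$. For each $i$, let $g_{i1}=1,g_{i2},\dots,g_{im}$ have these degrees, and suppose that the $m$ points $g_{ij}t_i$ are distinct. We consider two situations.
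\begin{itemize}
\item[(I)] There are $\rho<\rho'<1$ such that $|z(g_{ij}x_i)-z(x_i)^{p^{d_j}}|\le\rho$ for all $i,j$. If the chart meets $\mathcal D$, then also $|z(x_i)|^{p^{d_j}}\ge\rho'$.
\item[(II)] All the $x_i$ lie in one disc $\DD$, and $|u(x_i)|\le\rho<1$.
\end{itemize}
Let $\fn_i\supset\fm(x_i)$ be reductive subalgebras over $\Lbar$, all conjugate to a fixed $\fn\ne\fg$. In case (I), let $\cM$ be the conjugacy class of $\fn$. In case (II), let $\cM$ be any subvariety of that class in $\fsp(D_\DD\otimes\Lbar)$ that contains all the $\fn_i$ and whose members all contain $N$.

\begin{prop}\label{prop:tuples}
In both cases, $\lceil m/\delta\rceil\,(c(\fn)-1)<\dim\cM$.
\end{prop}
\begin{proof}
Let $Z\subset\Fl^m$ be the Zariski closure of the union of the sets $Y(\fn')^m$, for $\fn'\in\cM$. We first construct an affinoid $\mathcal A\subset\mathcal C_{\CC_p}^m$ and a closed analytic subset $\mathcal Z\subset\mathcal A$ that contains all the tuples $(g_{ij}x_i)_j$.

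In case (I), let $\mathcal A$ be the bundle of closed polydiscs defined by the stated inequalities. Given a point $(a_1,\dots,a_m)$ of $\mathcal A$, transport the Hodge flag at $a_j$ to the $d_j$th Frobenius image of $a_1$, and then apply the Frobenius structure. This gives $m$ flags on $\cH_{a_1}$ that depend analytically on the point. Since $Z$ is stable under $\GSp_n$, the condition that they lie in $Z$ defines a closed analytic subset $\mathcal Z$.

In case (II), let $\mathcal A$ be the product of the closed discs of radius $\rho$ that contain the tuples. Define $\mathcal Z$ by the condition $(\Fr^{d_j}F(a_j))_j\in Z$. On punctured discs, $F(a)$ differs by $\exp(N\log u(a))$ from a flag that is analytic on the whole disc. The set $Z$ is stable under $\exp(\CC_pN)^m$. So this condition also defines a closed analytic subset of $\mathcal A$, and it does not depend on the branches of the logarithm.

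By Lemma \ref{lem:conjugates}, $\mathcal Z$ contains all the tuples. As $\mathcal A$ is affinoid, one irreducible component $\mathcal Z_0$ contains infinitely many of them. Let $S$ be the Zariski closure in $C^m$ of the image of $\mathcal Z_0$. The $m$ coordinates on $S$ are distinct and non-constant. We can therefore choose $r=\lceil m/\delta\rceil$ of them that are pairwise inequivalent. Let $S'\subset C^r$ be the closure of the corresponding projection. By the Goursat--Ribet lemma, the monodromy group on the smooth locus of $S'$ is Zariski dense in $\Sp_n^r$.

Let $P$ be the bundle of $r$-tuples of symplectic frames over this smooth locus. Let $Z'\subset\Fl^r$ be the closure of the projection of $Z$, so that
\[
\operatorname{codim}Z'\ge r\,c(\fn)-\dim\cM .
\]
Let $V\subset P$ be the locus of frames in which the Hodge flags lie in $Z'$. Its dimension is $\dim S'+r\dim\Sp_n-\operatorname{codim}Z'$.

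Parallel transport and the Frobenius structure are horizontal similitudes. Hence the formal germ of $\mathcal Z_0$ at a general smooth point maps into the intersection of $V$ with a formal leaf. Its image is Zariski dense in $S'$. Identify $\CC_p$ with $\CC$. The formal intersection is then the completion of the complex analytic one, so the latter has a component of positive dimension with Zariski dense image in $S'$. Theorem \ref{thm:AS} gives $\operatorname{codim}Z'\le\dim S'-1\le r-1$, and the proposition follows.
\end{proof}

\subsection{Local degrees}
For an operator $\Phi$ on a space $W$, write $W^\Phi$ for the generalised eigenspace of the eigenvalue $1$. Fix a finite set of conjugacy classes of proper reductive subalgebras of $\fg$.

\begin{prop}\label{prop:inequality}
For all but finitely many exceptional points $t$, the following holds for every embedding $\QQ(t)\to\Qbar_p$ and every lift $x$ of $t$. Let $f=[\QQ_p(t):\QQ_p]$. If $\fn\supset\fm(x)$ belongs to one of the fixed classes and is normalised by $\Phi_x$, then
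\begin{equation}\label{eq:key}
\lceil f/\delta\rceil\,(c(\fn)-1)<\dim(\fg/\fn)^{\Phi_x}.
\end{equation}
\end{prop}
\begin{proof}
We pass to subsequences freely. We first show that $f$ is bounded on the set of exceptional points. Suppose that $f_i\to\infty$ along a sequence $x_i$, and put $m=\delta\dim\fg$.

If $|u(x_i)|\to1$, then Proposition \ref{prop:cluster} gives $m|\Delta|$ close conjugates of $x_i$ over $L$. Among them, $m$ have distinct images in $C$, and we are in case (I) with all $d_j=0$.

Otherwise, $|u(x_i)|\le\rho<1$. For large $i$, either the ramification index or the residue degree of $\QQ_p(t_i)$ is at least $m$. So $t_i$ has $m$ distinct conjugates under elements of degree between $0$ and $m-1$. If infinitely many $x_i$ lie in one disc, we are in case (II). If not, we discard the punctured discs and are in case (I).

In every case, Proposition \ref{prop:tuples} with $\fn_i=\fm(x_i)$ gives $\dim\fg\,(c(\fn)-1)<\dim\fg$. This contradicts Lemma \ref{lem:c}.

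Now suppose that \eqref{eq:key} fails for a sequence $(x_i,\fn_i)$. As $f$ is bounded, the $x_i$ lie in one finite extension of $\QQ_p$. So we are in case (II), with $m=f$, using all the conjugates of $t_i$ over $\QQ_p$. We may assume that $\Phi=\Phi_{x_i}$ and $k=\dim(\fg/\fn_i)^\Phi$ do not depend on $i$.

Let $\cM$ be the locus of conjugates $\fn'$ that contain $N$, are normalised by $\Phi$, and satisfy $\dim(\fg/\fn')^\Phi\le k$. Its tangent space at $\fn'$ consists of $\Phi$-fixed vectors in a quotient of $\fg/\fn'$. Hence $\dim\cM\le k$, and Proposition \ref{prop:tuples} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $\fn=\fm(x)$ in Proposition \ref{prop:inequality}, and put $c=c(\fn)$. By Lemma \ref{lem:c}, $\lceil f/\delta\rceil<4c/(c-1)\le8$.
\end{proof}

\section{A finiteness criterion}\label{sec:criterion}
We now give conditions under which \eqref{eq:key} cannot hold. Multiplicities of eigenvalues are algebraic multiplicities.

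\begin{thm}\label{thm:criterion}
For every $0<\theta<1/3$ there are $\varepsilon>0$ and $n_0$ with the following property. Consider a symplectic family with $\delta=1$, rank $n\ge n_0$, and all Hodge numbers at most $\varepsilon n$. Suppose that there are infinitely many primes $p$ such that, whenever $x\in C'(\Qbar_p)$ lies above a point of degree $f\le2$ over $\QQ_p$, every eigenvalue of $\Phi_x$ has multiplicity at most $(1-\theta)fn/2$. Then the family has only finitely many exceptional points.
\end{thm}

The proof uses the following estimate.

\begin{lem}\label{lem:group}
For every $\eta>0$ there are $\varepsilon>0$ and $n_0$ with the following property. Suppose that $n\ge n_0$ and that all Hodge numbers are at most $\varepsilon n$. Let $\fm\ne\fg$ be reductive and contain a grading element. Let $\Phi$ be a similitude normalising $\fm$, whose eigenvalues have multiplicity at most $\mu n$, where $\mu\le1$. Then $\fm$ lies in a proper subalgebra $\fn$ that is normalised by $\Phi$, is semisimple or equal to a Levi subalgebra $\mathfrak{gl}_{n/2}$, and is such that $W=\fg/\fn$ satisfies
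\[
\dim W^\Phi\le\max(\tfrac13,\mu+\eta)\dim W,\qquad c(\fn)-1\ge(\tfrac12-\eta)\dim W .
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Take $\eta=\theta/10$, and choose a large prime $p$ as in the hypothesis. For $x$ above an exceptional point, apply Lemma \ref{lem:group} to $\fm(x)$ and $\Phi_x$. The algebras $\fn$ that arise fall into finitely many classes. We obtain
\[
\dim W^{\Phi_x}\le f(\tfrac12-\eta)\dim W\le f\,(c(\fn)-1).
\]
The first inequality follows from the hypothesis if $f\le2$, and is trivial if $f\ge3$. So \eqref{eq:key} fails at every exceptional point, and there are only finitely many of them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:group}]
Scale $\Phi$ into $\Sp_n$, and let $V$ be the standard representation. Write $\pi_V(\lambda)$ for the proportion of the eigenvalues of $\Phi$ on $V$ that equal $\lambda$. We use the same notation for other spaces on which $\Phi$ acts. Then $\sum\pi_V(\lambda)^2\le\mu$, and
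\begin{equation}\label{eq:centraliser}
\dim\fg^\Phi=\tfrac12n^2\sum\pi_V(\lambda)^2+O(n).
\end{equation}
The centraliser of a grading element in $\fg$ has dimension at most $\varepsilon n^2/2$. By \eqref{eq:codim}, the second inequality of the lemma therefore holds whenever $\dim W\ge n^2/4$.

Both $\Phi$ and duality permute the $\fm$-isotypic components of $V$, and these two permutations commute. We distinguish three cases according to the action of the group they generate.

\smallskip
\emph{Case 1: there are several orbits.} Then $V=A\perp B$, with $A$ and $B$ nonzero and stable under $\fm$ and $\Phi$. Take $\fn=\fsp(A)\oplus\fsp(B)$, so that $W=A\otimes B$. Put $a=\dim A/n$. We have $\pi_A^a\pi_B^{1-a}\le a\pi_A+(1-a)\pi_B\le\mu$. Hence
\[
\frac{\dim W^\Phi}{\dim W}=\sum\pi_A(\lambda)\pi_B(\lambda)\le\mu\sum\pi_A(\lambda)^{1-a}\pi_B(\lambda)^{a}\le\mu .
\]
For a grading element in $\fn$, we have $\dim W_0\le\varepsilon n\min(\dim A,\dim B)\le2\varepsilon\dim W$. This gives the second inequality.

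\smallskip
\emph{Case 2: there is one orbit, with several elements.} The group is abelian, so we can gather the components into a prime number $k$ of blocks that are permuted transitively. Let $\fn$ be the stabiliser of the blocks. Then $\dim W\ge n^2/4$.

If $k$ is odd, the blocks are mutually orthogonal, and $\Phi$ permutes their pairwise tensor products in cycles of length $k$. So $\dim W^\Phi\le\frac13\dim W$. If $k=2$, then $\fn$ is the fixed algebra of an involution that commutes with $\operatorname{Ad}\Phi$. Applying \eqref{eq:involution} to the reductive algebra $\fg^\Phi$, we find
\[
\dim W^\Phi\le\tfrac12\dim\fg^\Phi+O(n)\le\tfrac14\mu n^2+O(n).
\]

\smallskip
\emph{Case 3: $V$ is isotypic.} Then $\fm$ is semisimple, and we take $\fn=\fm$. If $\dim\fm\le\eta n^2/10$, the result follows from \eqref{eq:centraliser}.

Suppose that $\dim\fm>\eta n^2/10$. The irreducible constituent of $V$ is a tensor product of self-dual representations of the simple factors of $\fm$. All but the largest of them, say $B$, have dimension at most $\sqrt n$. So the other factors of $\fm$ have total dimension $O(n\log n)$.

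A simple Lie algebra with an irreducible representation of dimension $b$ has dimension $O(b)$, unless this is a natural representation of a classical algebra. So, for large $n$, the factor acting on $B$ is $\fsp(B)$ or $\mathfrak{so}(B)$, and it is normalised by $\Phi$. Thus $V=A\otimes B$ and $\Phi=\Phi_A\otimes\Phi_B$, with $\Phi_B$ an isometry. Since $\fm\ne\fg$, we have $b=\dim B\le n/2$.

The distribution $\pi_V$ is the convolution of $\pi_A$ and $\pi_B$, so $\sum\pi_V(\lambda)^2\le\sum\pi_B(\lambda)^2$. Using \eqref{eq:centraliser} for both $V$ and $B$, we get
\[
\dim W^\Phi\le\tfrac12(n^2-b^2)\mu+O(n),\qquad\dim W=\tfrac12(n^2-b^2)+O(n\log n).
\]
This proves both inequalities.
\end{proof}

\section{Hypergeometric families}\label{sec:hgm}
Throughout this section, $Q$ is symplectic of rank $n\ge6$ and $\gamma$ is prime. We write $h_0,h_1,h_\infty$ for the local monodromies of $\HH$, and $P_d$ for the $d$th cyclotomic polynomial. By Levelt's theorem, we may take $h_\infty$ and $h_0^{-1}$ to be the companion matrices of $q_\infty$ and $q_0$. In particular, they have one Jordan block for each eigenvalue. The matrix $h_1$ is a transvection. As $\gamma$ is prime, the monodromy group is primitive, and it is Zariski dense in $\Sp_n$ \cite[Theorems 5.3 and 6.5]{BH}.

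\subsection{Realisation}\label{sec:realisation}
Let $\pi$ be the family of the $Z_t$. By \cite[Theorem 1.1]{AG}, $\HH$ is the weight $\kappa$ part of the primitive part of $R^\kappa\pi_!\CC$, provided that $R^\kappa\pi_!\CC$ has non-trivial monodromy at $1$.

This proviso always holds, by the work of Katz. For nontrivial additive characters and their Gauss sums $g$, the usual count (compare \cite{BCM}) gives
\[
\#Z_t(\FF_q)=\frac{(q-1)^{l-2}}q+\frac1{q(q-1)}\sum_\chi\overline\chi(\Gamma t)\prod_jg(\chi^{\gamma_j}).
\]
Take $q\equiv1$ modulo all the $\gamma_j$. By the Hasse--Davenport relation, the last term is, up to a constant twist, the trace function of a hypergeometric complex. By \cite[8.4.2 and 8.4.7]{Katz}, its constituents are Kummer sheaves and one irreducible sheaf of rank $n$, which has non-trivial monodromy at a point of $\Gm$. By Chebotarev's theorem, this sheaf occurs in $R\pi_!$ in every large characteristic. The sheaves $R^i\pi_!$ with $i\ne\kappa$ are constant, and $R^\kappa\pi_!$ is lisse on $U$. The proviso follows.

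Let $X\to U$ be a smooth projective compactification of the family as in \cite[\S2.2.1]{AG}. Its boundary strata are smooth over all of $\Gm$. So the summands of $H^\kappa(X_t)$ other than $\HH$ extend over $\Gm$, and have finite monodromy. We thus obtain a symplectic family with $w=\kappa$ and $\VV\otimes\CC\simeq\HH$.

\subsection{Correspondences}
Let $N_0$ and $N_\infty$ be the logarithms of the unipotent parts of $h_0$ and $h_\infty$.

\begin{lem}\label{lem:delta}
Suppose that $\operatorname{rk}N_0\ge2$. Suppose also that either $N_\infty=0$, or $\operatorname{rk}N_\infty\ge2$ and $Q(T)Q(-T)\ne1$. Then $\delta=1$.
\end{lem}
\begin{proof}
The correspondences on $\PP^1$ defined by pairs of equivalent morphisms are finite in number, and are closed under transposition and composition. They are therefore the components of the fibre square of a rational function $\psi$ of degree $\delta$. The local system of Lie algebras $\fsp(\VV)$ has no non-trivial automorphisms on any finite cover. Hence it descends along $\psi$ over a dense open set. The rank of the logarithm of the local monodromy is then constant on the fibres of $\psi$.

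Suppose that $\delta>1$. Then $\psi$ is totally ramified at $1$.

If $N_\infty=0$, then $\psi$ is also totally ramified at $0$, and so is unramified elsewhere. The point $\infty$ then has the same projective monodromy as a point of $U$. This is absurd, as $h_\infty$ is not scalar.

In the other case, $\psi$ cannot be totally ramified at three points, so $\{0,\infty\}$ is a fibre. By the Riemann--Hurwitz formula, there is exactly one further ramification point, and it is simple. The descended local system is not abelian, so it has a third singular point, and every preimage of that point is ramified. Hence $\delta=2$, and the covering involution exchanges $0$ and $\infty$. So $h_0$ is conjugate to $\pm h_\infty$. As $q_0$ and $q_\infty$ are coprime, this gives $q_\infty(T)=q_0(-T)$, contrary to the hypothesis.
\end{proof}

\subsection{Frobenius eigenvalues}
Let $R$ be the least common multiple of the $\gamma_j$. Call a large prime $p$ \emph{suitable} if it is a primitive root modulo each odd prime power dividing $R$, and is congruent to $3$ modulo the power of $2$ dividing $R$. There are infinitely many suitable primes. If $d\mid R$ and $d\nmid24$, such a prime has order at least $4$ modulo $d$.

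Let $x$ lie above a point $t$ of degree $f\le2$ over $\QQ_p$, so that $q=p$ or $q=p^2$. Let $\bar t\in\PP^1(\FF_q)$ be the reduction of $t$.

\begin{lem}\label{lem:cusps}
If $p$ is suitable and $\bar t\in\{0,\infty\}$, then every eigenvalue of $\Phi_x$ has multiplicity at most $fn/4+24$.
\end{lem}
\begin{proof}
The disc $\DD$ is a Kummer cover of the residue disc of $\bar t$. Decompose $D_\DD=\bigoplus D_\alpha$ according to the exponents $\alpha\in\QQ/\ZZ$ at that point. On each $D_\alpha$, the operator $N$ is a single Jordan block. The map $\Phi_x$ sends $D_\alpha$ to $D_{q\alpha}$, and $N\Phi_x=q\Phi_xN$.

So, for an orbit of length $k$, the eigenvalues of $\Phi_x^k$ on $D_\alpha$ form a geometric progression of ratio $q^k$. Hence $\Phi_x$ has simple eigenvalues on the sum of the $D_\alpha$ in that orbit. At most $24$ exponents have order dividing $24$. The others lie in orbits of length at least $4$ if $q=p$, and at least $2$ if $q=p^2$.
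\end{proof}

If $\bar t\in\Gm(\FF_q)$, then $\Phi_x$ is the Frobenius of the $F$-isocrystal at $\bar t$, or of its nearby cycles when $\bar t=1$. Its characteristic polynomial has rational coefficients, and equals that of a geometric Frobenius element over $\FF_q$ at $\bar t$ on the $\ell$-adic sheaf $\VV_\ell$, for every $\ell\ne p$. Indeed, this holds for all of $H^\kappa$ on $U$ by \cite{KM}. It passes to the unique constituent with infinite monodromy, and to the point $1$, by the theory of companions and their local compatibility \cite[Th\'eor\`eme 9.8]{DelConst}, \cite{Abe}.

\begin{lem}\label{lem:congruence}
Let $\ell$ be a prime. Suppose that $\gcd(q_0,q_\infty)\in\FF_\ell[T]$ has at least $\theta n$ roots, counted with multiplicity, whose order does not divide $24$. If $p$ is suitable and $\bar t\in\Gm(\FF_q)$, then every eigenvalue of $\Phi_x$ has multiplicity at most $(1-\theta/2)fn/2$.
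\end{lem}
\begin{proof}
Let $b$ be the greatest common divisor. Modulo $\ell$, both companion matrices preserve the space of multiples of $b$, and both act as $T$ on the quotient $\FF_\ell[T]/(b)$. So each root $\zeta$ of $b$ gives a Kummer character in the reduction of the monodromy representation.

Let $\overline V$ be the semisimplified reduction of $\VV_\ell$, as a representation over $\overline{\FF}_\ell$ of the arithmetic fundamental group of $U_{\FF_p}$. It is geometrically semisimple. The geometric isotypic components of the characters $\zeta$ of order not dividing $24$ span a subrepresentation $A$ of dimension $a\ge\theta n$.

A Frobenius element over $\FF_q$ permutes these components as $\zeta\mapsto\zeta^{q}$ or its inverse does. So each of its eigenvalues on $A$ has multiplicity at most $a/4$ if $q=p$, and at most $a/2$ if $q=p^2$. In the second case $f=2$, and the multiplicities of $\Phi_x$ are at most $n-a/2$, as required.

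Suppose that $q=p$. Each eigenvalue $\lambda$ of $\Phi_x$ has a partner $\lambda'\ne\lambda$ of the same multiplicity. If $\lambda^2\ne p^w$, we take $\lambda'=p^w/\lambda$. Otherwise $\lambda$ is irrational, because $w$ is odd, and we take its conjugate $-\lambda$. Reducing modulo $\ell$, we see that $\lambda$ and $\lambda'$ have total multiplicity at most $(n-a)+a/2$. This proves the lemma.
\end{proof}

Combining Theorem \ref{thm:criterion} with Lemmas \ref{lem:delta}, \ref{lem:cusps} and \ref{lem:congruence}, we obtain:

\begin{thm}\label{thm:explicit}
For every $0<\theta<1/2$ there are $\varepsilon>0$ and $n_0$ with the following property. A symplectic hypergeometric family of rank $n\ge n_0$ has only finitely many exceptional points if:
\begin{enumerate}
\item $\gamma$ is prime;
\item each of $q_0$ and $q_\infty$ has a factor $P_d^2$ with $d\ge3$, and $Q(T)Q(-T)\ne1$;
\item modulo some prime $\ell$, the polynomials $q_0$ and $q_\infty$ have at least $\theta n$ common roots of order not dividing $24$;
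\item all Hodge numbers are at most $\varepsilon n$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{thm:dwork}}
Here $k$ is a power of a prime $\ell\ge5$, and
\[
n=k-1,\qquad q_0=(T-1)^n,\qquad q_\infty=\frac{T^k-1}{T-1}.
\]
All nonzero Hodge numbers equal $1$, and $\delta=1$ by Lemma \ref{lem:delta}. Let $p$ be suitable.

Modulo $\ell$ we have $q_0=q_\infty$, so the geometric monodromy is unipotent. Hence all Frobenius elements over $\FF_q$ have the same eigenvalues modulo $\ell$. We compute them at $0$, where $N$ is a single Jordan block. They are $\lambda,\lambda q,\dots,\lambda q^{n-1}$ for some unit $\lambda$. As $p$ has order $\ell-1\ge4$ modulo $\ell$, each has multiplicity at most $fn/4+1$. Together with Lemma \ref{lem:cusps}, this verifies the hypothesis of Theorem \ref{thm:criterion} with $\theta=1/4$, for large $k$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
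We show that almost all $Q\in\cF_n$ satisfy the conditions of Theorem \ref{thm:explicit}, for a fixed $\theta>0$.

Write $Q=\prod_dP_d^{m_d}$, and let $\phi$ be Euler's function. Then $Q\in\cF_n$ if and only if $m_1$ is even and
\[
\sum_d\phi(d)m_d^+=\sum_d\phi(d)m_d^-=n ,
\]
where $m^\pm=\max(\pm m,0)$. We use the classical fact that the number of $d$ with $\phi(d)\le y$ has order $y$ \cite{Bateman}.

\subsection{Conditions (1), (2) and (3)}
We use the standard conditioning device for random partitions \cite{Fristedt}. For $s>0$, let the $m_d$ be independent random integers, with $\Pr(m_d=j)$ proportional to $e^{-s|j|\phi(d)}$. Conditioned on the event $Q\in\cF_n$, their law is uniform on $\cF_n$.

The sums $S_\pm=\sum_{d\ge3}\phi(d)m_d^\pm$ are even. They have a common mean of order $s^{-2}$, and variance $O(s^{-3})$. Choose $s\asymp n^{-1/2}$ so that the mean is $n-n^{4/5}$. By Chebyshev's inequality, both $n-S_\pm$ lie in $[0,2n^{4/5}]$ with probability at least $1/2$. In that case, the values $m_1=n-S_+$ and $m_2=S_--n$ give an element of $\cF_n$. Hence
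\[
\Pr(Q\in\cF_n)\gg s^2\exp(-4sn^{4/5})\ge\exp(-O(n^{3/10})).
\]
It follows that an event of probability at most $\exp(-n^{2/5})$ occurs for a vanishing proportion of $\cF_n$.

Let $J$ be the set of odd $d\in[1/s,2/s]$ with $\phi(d)\ge d/4$. It has $\gg\sqrt n$ elements, as $d/\phi(d)$ has mean less than $2$ over the odd integers. For $d\in J$, the events
\[
m_d\ge2,\qquad m_{2d}\le-2,\qquad m_{4d}\ne0
\]
hold together with probability bounded below, independently for different $d$. By Chernoff's bound, for almost all $Q$ they hold for $\gg\sqrt n$ elements of $J$. This gives (2), because $P_{4d}(-T)=P_{4d}(T)$. It also gives (3) with $\ell=2$ and an absolute constant $\theta>0$, because $P_{2d}\equiv P_d$ modulo $2$.

If a prime $k$ divides all the $\gamma_j$, then $k\le n$ and $Q$ is a function of $T^k$. So $m_{kd}=m_d$ for all primes $d\ne k$. The interval $[1/s,2/s]$ contains $\gg\sqrt n/\log n$ primes $d$. For these, the equalities are independent events with probability bounded away from $1$. Summing over $k$ gives (1).

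In the same way, almost all $Q$ have $m_d<0$ for $\gg\sqrt n/\log n$ primes $d\in[1/s,2/s]$. We call such $Q$ \emph{rich}.

\subsection{Condition (4)}
The involution $Q\mapsto1/Q$ preserves $\cF_n$ and the Hodge numbers, so we may assume that $m_1\le0$. Let $\alpha_1\le\dots\le\alpha_n$ and $\beta_1,\dots,\beta_n$ in $[0,1)$ be the arguments, divided by $2\pi$, of the roots of $q_\infty$ and $q_0$. By Fedorov's theorem \cite{Fedorov}, conjectured in \cite{CG}, the Hodge numbers are the sizes of the level sets of the function
\[
\varrho(k)=k-\#\{j:\beta_j<\alpha_k\}.
\]
It is enough to show that the number of pairs $k<k'$ with $\varrho(k)=\varrho(k')$ is $o(n^2)$ for almost all $Q$. Put $\eta=n^{-1/10}$.

First consider the pairs with $\alpha_{k'}-\alpha_k<\eta$. An interval of length $\eta$ contains at most $\eta\phi(d)+n^{o(1)}$ reduced fractions of denominator $d$, and $q_\infty$ has $O(\sqrt n)$ distinct irreducible factors. So the interval contains $O(\eta n)$ distinct values $\alpha_{k'}$. Indices with the same value of $\alpha$ have distinct levels. Hence there are $O(\eta n^2)$ such pairs.

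Let $A(Q)$ be the number of remaining pairs. Take a rich $Q$, one such pair, and a prime $d\in[1/s,2/s]$ with $m_d<0$. Replace one factor $P_d$ of $q_0$ by $(T-1)^{d-1}$. This gives an element $Q'\in\cF_n$ with the same $\alpha$, for which
\[
\varrho(k')-\varrho(k)=d\,(\alpha_{k'}-\alpha_k)+O(1).
\]
So the triple $(Q',k,k')$ determines $d$, and hence $Q$, up to $O(1/\eta)$ choices. Therefore
\[
\frac{\sqrt n}{\log n}\sum_{Q\ \mathrm{rich},\ m_1\le0}A(Q)\ll\frac{n^2}{\eta}\,\#\cF_n .
\]
By Markov's inequality, $A(Q)=o(n^2)$ for almost all $Q$. This proves (4), and completes the proof of Theorem \ref{thm:main}. \qed

\begin{rem}
In even weight, the last step of Lemma \ref{lem:congruence} fails, because the eigenvalue $p^{w/2}$ has no partner. We do not know how to exclude points of local degree one in that case.
\end{rem}

\end{document}
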